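# Reflections, fixed points, and the slice-Bennequin inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta$ be a braid on $n$ strings with exponent sum $e(\beta)$. The slice-Bennequin inequality says that a smooth oriented surface in $D^4$ without closed components, bounded by the closure of $\beta$, has Euler characteristic at most $n-e(\beta)$. Rudolph deduced this from a gauge-theoretic theorem of Kronheimer and Mrowka, and later proofs use Floer or Khovanov homology. This note proves it from Markov's theorem on braids and Brouwer's fixed point theorem. We attach a reflection of $\mathbb R^n$ to each crossing and ask how far the product can be kept from the identity. The largest computation involves $3\times3$ matrices. As consequences we recover the slice Euler characteristic of quasipositive links and the minimality of nonsingular pieces of complex plane curves.

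## 1. A brief history of the inequality

Links in $S^3=\partial D^4$ will be smooth and oriented, and surfaces in $D^4$ will be compact, oriented, and smoothly and properly embedded. For a link $L$, write $\chi_s(L)$ for the maximum of $\chi(F)$ over surfaces $F\subset D^4$ that have boundary $L$ and no closed components. A knot is *slice* when this maximum is $1$. A braid $\beta$ in the $n$-string braid group $B_n$ has a *closure* $\widehat\beta\subset S^3$ and an *exponent sum* $e(\beta)$ in the standard generators $\sigma_1,\dots,\sigma_{n-1}$.

Bennequin [1] bounded the Euler characteristic of any Seifert surface of $\widehat\beta$ by $n-e(\beta)$, and conjectured that
$$\chi_s(\widehat\beta)\le n-e(\beta).$$
Kronheimer and Mrowka [8] used gauge theory to compute $\chi_s$ for links of plane curve singularities. Rudolph [16] showed that their theorem implies Bennequin's conjecture, and also implies that every nonsingular piece of complex curve in $D^4$ realizes $\chi_s$ of its boundary.

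The invariant $\tau$ of Ozsváth and Szabó [12] led to a second proof, due to Livingston [9]. Combinatorial proofs followed. Plamenevskaya [13] and Shumakovitch [18] obtained the inequality from Rasmussen's invariant [14] in Khovanov homology, and Sarkar [17] established the required properties of $\tau$ with grid diagrams. These are the simplest proofs I know. Each must construct a filtered chain complex, compute its total homology, prove invariance under moves of diagrams, and control the filtration under cobordisms.

The proof below uses no chain complex. Each letter of a braid word carries a reflection depending on a parameter in $[-1,1]$. The parameters of the positive letters are free, while those of the negative letters are governed by continuous equations of our choosing. We try to force the product of the reflections, minus the identity, to have large rank. The best rank that can be forced is an invariant of the braid, and its behavior under Markov moves and band moves follows from one pair of inequalities.

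Section 2 collects the preliminaries. Section 3 defines the invariant and proves the slice-Bennequin inequality. Section 4 derives the statements about quasipositive links and complex curves, including the theorem of Kronheimer and Mrowka that was Rudolph's starting point.

**Remarks.** (1) Sections 2 and 3 quote only Brouwer's theorem, the theorems of Alexander and Markov, and the usual Morse position of a surface in $D^4$.

(2) The final step, which uses two link invariants that differ by at most $2$ on knots, is modeled on Rasmussen's $s_{\min}$ and $s_{\max}$ [14] and on the cobordism arguments of [17, 11]. The passage from braids to complex curves in §4 is Rudolph's.

(3) Matrices with one parameter for each crossing are familiar from braid varieties [3]. Lemma 3 is a classical fact about Euler angles; for the general parametrization of Bruhat cells by rotations, see [5]. The unequal treatment of positive and negative letters was suggested by the action of braid groups on sheaves on flag varieties (cf. [15]) and by the Morton–Franks–Williams inequality [10, 4]. Cancelling a pair of letters by feedback is an idea from traced monoidal categories [6]. I have not found the invariant of §3, or this proof, in the literature.

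## 2. Bands and reflections

### Closed braids and band moves

Write $O_a$ for the trivial link with $a$ components, $O=O_1$, and $\sqcup$ for split union. For $\beta\in B_n$, let $\beta'\in B_{n+1}$ be $\beta$ with a trivial last string added. Its closure is $\widehat\beta\sqcup O$.

**Theorem** (Alexander, Markov; see [2]). *Every link is isotopic to a closed braid. Two braids have isotopic closures if and only if they are related by a sequence of conjugations, stabilizations $\beta\mapsto\sigma_n^{\pm1}\beta'$ $(\beta\in B_n)$, and inverses of stabilizations.*

A *band move* is an orientation-compatible surgery on a link along an embedded band. Inserting a generator into a closed braid is an example. The next two lemmas are standard.

**Lemma 1.** *If $L_1$ is obtained from $L_0$ by a band move, then there are $n$, $i$, and $\beta\in B_n$ such that $L_0$ is isotopic to $\widehat\beta$ and $L_1$ is isotopic to $\widehat{\sigma_i\beta}$.*

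*Proof.* Shrink the band into a small ball. There, arrange that $L_0$ consists of two parallel strands with the same direction, and that the band is short and has the half twist that produces a positive crossing. Then $L_1$ has a diagram with a marked positive crossing whose oriented smoothing gives a diagram of $L_0$.

Vogel's version of Alexander's theorem [19] turns any diagram into a closed braid diagram, using isotopies of $S^2$ and Reidemeister II moves that create crossings. These moves can be made away from the marked crossing. That crossing becomes a letter $\sigma_i$, which we move cyclically to the front of the word. Deleting it gives $L_0$. ∎

**Lemma 2** (cf. [7], [11, §2.6]). *Let a knot $K$ bound a connected surface $F\subset D^4$. Then there is a sequence of links*
$$O_a=L_0,\ L_1,\ \dots,\ L_k=K\sqcup O_b,\qquad \chi(F)=a+b-k,$$
*in which each is obtained from the preceding one by a band move, and at least one is a knot.*

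*Proof.* Isotope $F$, fixing its boundary, so that the radius is a Morse function on $F$ with $a$ minima at one level, $k$ saddles at a higher level, and $b$ maxima higher still. The saddles are $k$ disjoint bands that convert $O_a$ into $K\sqcup O_b$, and they may be attached in any order. Removing disks around the maxima leaves $F$ connected, so some $a-1$ of the bands join the $a$ disks around the minima into a single disk. Attach these bands first. Then $L_{a-1}$ is a knot. ∎

### Reflections

**Definitions.** Put $I=[-1,1]$, and $\bar t=\sqrt{1-t^2}$ for $t\in I$. Let $R_i(t)$ be the $n\times n$ matrix that agrees with the identity except for the block
$$\begin{pmatrix}t&\bar t\\ \bar t&-t\end{pmatrix}$$
in rows and columns $i,i+1$. It is an orthogonal reflection in a hyperplane.

A *sign matrix* is a diagonal matrix with diagonal entries $\pm1$. Let $E_j$ be the sign matrix whose only entry $-1$ is in place $j$. Thus $R_i(1)=E_{i+1}$, while $R_i(0)$ is the matrix of the transposition $(i\ \ i+1)$.

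For a square matrix $A$, put
$$r(A)=\operatorname{rank}(A-1).$$

We will use three immediate facts.

* **(F1)** $R_i(t)^2=1$, and $R_i(t)$ commutes with $R_j(u)$ when $|i-j|\ge2$.
* **(F2)** If $D=\operatorname{diag}(d_1,\dots,d_n)$ is a sign matrix and $D^{(i)}$ is obtained by exchanging $d_i$ and $d_{i+1}$, then $DR_i(t)=R_i(d_id_{i+1}t)\,D^{(i)}$.
* **(F3)** The function $r$ is invariant under conjugation, and each set $\{A:r(A)\ge k\}$ is open. If $R$ is a reflection and $A,B$ are orthogonal, then $|r(ARB)-r(AB)|\le1$, because $ARB-AB$ has rank one.

The reflections also satisfy a braid relation, after a change of parameters.

**Lemma 3.** *There is a homeomorphism $\varphi$ of the open cube $(-1,1)^3$ such that*
$$R_i(a)R_{i+1}(b)R_i(c)=R_{i+1}(a')R_i(b')R_{i+1}(c')$$
*whenever $(a,b,c)=\varphi(a',b',c')$.*

*Proof.* We may take $n=3$ and $i=1$. It suffices to show that each side maps the open cube homeomorphically onto
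$$\Omega=\{A\in \mathrm O(3):\det A=-1,\ A_{13}>0,\ A_{31}>0\}.$$
Multiplication gives
$$R_1(a)R_2(b)R_1(c)=\begin{pmatrix}*&*&\bar a\bar b\\ *&*&-a\bar b\\ \bar b\bar c&-\bar bc&-b\end{pmatrix},$$
which lies in $\Omega$ when $a,b,c\in(-1,1)$.

Conversely, let $A\in\Omega$. Its third row and third column are unit vectors with positive first entries. They therefore have the displayed form for unique $a,b,c\in(-1,1)$, and these numbers depend continuously on $A$. Let $N$ be the corresponding product. Since $N$ and $A$ have the same third column and third row, the rotation $N^{-1}A$ fixes the basis vector $\mathbf e_3$ and also $A^{-1}\mathbf e_3$. These two vectors are independent because $A_{31}\ne0$. Hence $N=A$, which settles the left side.

Exchanging the first and third coordinates preserves $\Omega$ and interchanges $R_1(t)$ with $R_2(-t)$. This settles the right side. ∎

## 3. Forced rank; the slice-Bennequin inequality

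### Systems of equations for a braid word

**Definitions.** Let $w=\sigma_{i_1}^{\epsilon_1}\cdots\sigma_{i_\ell}^{\epsilon_\ell}$, with $\epsilon_j=\pm1$, be a word in the generators of $B_n$. Give its $j$th letter a variable $t_j\in I$, and put
$$M_w(t)=R_{i_1}(t_1)\cdots R_{i_\ell}(t_\ell).$$
This matrix ignores the exponents $\epsilon_j$, which enter only through the following definition.

A *system* for $w$ has the variables $t_1,\dots,t_\ell$ and finitely many *auxiliary* variables $t_{\ell+1},\dots,t_m\in I$, possibly none. The variables of the positive letters are *free*. Every other variable $t_j$, whether negative or auxiliary, has exactly one equation
$$t_j=h_j(t_1,\dots,t_m),\qquad h_j:I^m\to I\ \text{ continuous}.$$

Once values are given to the free variables, the equations ask for a fixed point of a continuous self-map of a cube. By Brouwer's theorem there is one. So **every system has a nonempty compact set of solutions** in $I^m$.

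For a sign matrix $D$, the *forced rank* is
$$\rho(w,D)=\max_{\mathcal S}\ \min_{t\text{ solves }\mathcal S}\ r\bigl(DM_w(t)\bigr)\ \in\{0,1,\dots,n\},$$
where $\mathcal S$ ranges over all systems for $w$.

**Examples.** If all letters of $w$ are positive, then $\rho(w,D)$ is the minimum of $r(DM_w(t))$ over $I^\ell$. If all are negative, it is the maximum. As $D$ varies, $\rho(\sigma_1^3,D)$ takes the values $0,1$ in $B_2$, while $\rho(\sigma_1^{-3},D)$ takes the values $1,2$.

To prove an inequality $\rho(v,D')\ge\rho(w,D)$, we start from any system for $w$ and construct a system for $v$ that forces at least the same rank.

**Lemma 4.** *The number $\rho(w,D)$ depends only on $D$ and the braid represented by $w$.*

*Proof.* Two words for the same braid are related by the following three kinds of move.

*Cancellation.* Let $v$ be obtained from $w$ by inserting $\sigma_i\sigma_i^{-1}$ or $\sigma_i^{-1}\sigma_i$. Call the variable of the new negative letter $x$ and that of the new positive letter $y$. By (F1), $M_v=M_w$ whenever $x=y$.

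Given a system for $w$, adjoin $x$ and $y$, and give $x$ the equation $x=y$. This is a system for $v$. Its solutions solve the original system and have $M_v=M_w$, so $\rho(v,D)\ge\rho(w,D)$.

Given a system for $v$, keep all its equations, regard $x$ and $y$ as auxiliary, and give the formerly free variable $y$ the equation $y=x$. This is a system for $w$. Again its solutions solve the original system and have $M_w=M_v$, so $\rho(w,D)\ge\rho(v,D)$.

*Replacing $\sigma_i\sigma_j$ by $\sigma_j\sigma_i$, where $|i-j|\ge2$.* Exchange the two variables and use (F1).

*Replacing $\sigma_i\sigma_{i+1}\sigma_i$ in $w$ by $\sigma_{i+1}\sigma_i\sigma_{i+1}$, giving $v$.* Let $\mathcal S$ be a system for $w$ that forces rank at least $k$. The matrices $DM_w(t)$, for $t$ solving $\mathcal S$, form a compact subset $C$ of the open set $\{r\ge k\}$.

Let $y\in I^3$ be the free variables of the three old letters and $y'\in I^3$ those of the three new ones. For $0<\delta<1$, form a system for $v$ by keeping the equations of $\mathcal S$, making $y$ auxiliary, and adding the three equations
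$$y=\varphi\bigl((1-\delta)y'\bigr).$$
Their right sides are continuous on the closed cube. Any solution of the new system solves $\mathcal S$. By Lemma 3, replacing $y'$ by $(1-\delta)y'$ in $DM_v$ at such a solution gives the matrix $DM_w\in C$. Since $M_v$ is uniformly continuous, for small $\delta$ the matrix $DM_v$ lies in $\{r\ge k\}$ at every solution. Hence $\rho(v,D)\ge\rho(w,D)$. The reverse inequality follows in the same way from $\varphi^{-1}$. ∎

We may now write $\rho(\beta,D)$ for $\beta\in B_n$. Let $\pi$ be the permutation whose matrix is $M_w(0)$, for a word $w$ representing $\beta$. Its cycles correspond to the components of $\widehat\beta$.

**Lemma 5.** *For $\beta\in B_n$ and any sign matrix $D$:*

* (a) $\rho(\beta,D)-1\le\rho(\sigma_i\beta,D)\le\rho(\beta,DE_{i+1})$;
* (b) $\rho(\beta',D\oplus1)=\rho(\beta,D)$ *and* $\rho(\beta',D\oplus(-1))=\rho(\beta,D)+1$;
* (c) $\rho(\sigma_i^{\pm1}\beta,D)=\rho(\beta\sigma_i^{\pm1},D^{(i)})$;
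* (d) $\rho(\beta,D)$ *depends on $D$ only through the products of its diagonal entries over the cycles of $\pi$.*

*Proof.* Fix a word $w$ for $\beta$.

(a) A system for $w$ becomes a system for $\sigma_iw$ when we adjoin one free variable. The matrix gains one reflection, so (F3) gives the first inequality. A system for $\sigma_iw$ becomes a system for $w$ when we make the first letter's variable $y$ auxiliary and give it the equation $y=1$. At its solutions $DM_{\sigma_iw}=DE_{i+1}M_w$, which gives the second inequality.

(b) The word and its systems are unchanged, and the matrix gains a diagonal block $(1)$ or $(-1)$.

For (c) and (d), note that changing the signs of some variables carries systems to systems.

(c) By (F2), $DR_i(y)M_w$ is conjugate to $D^{(i)}M_wR_i(d_id_{i+1}y)$.

(d) Repeated use of (F2) gives $M_w(t)E_j=E_{\pi(j)}M_w(t')$, where $t'$ is obtained from $t$ by sign changes that do not depend on $t$. So conjugation by $E_j$ takes $DM_w(t)$ to $DE_jE_{\pi(j)}M_w(t')$. It follows that $\rho(\beta,D)=\rho(\beta,DE_jE_{\pi(j)})$. These changes of $D$ connect any two sign matrices that have the same products over the cycles. ∎

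### Two link invariants

**Lemma 6.** *The set of integers*
$$\{\,e(\beta)-n+2\rho(\beta,D):D\text{ an }n\times n\text{ sign matrix}\,\}$$
*depends only on the isotopy class of $\widehat\beta$.*

*Proof.* By Lemma 5(c), the set is unchanged by conjugation. By Markov's theorem, it remains to consider the stabilizations $\gamma_\pm=\sigma_n^{\pm1}\beta'$.

Put $k=\rho(\beta,D)$ and $D_\pm=D\oplus(\pm1)$, so that $D_\pm E_{n+1}=D_\mp$. Apply Lemma 5(a) to $\gamma_+=\sigma_n\beta'$ and to $\beta'=\sigma_n\gamma_-$, and use Lemma 5(b). This gives
$$k=\rho(\beta',D_-)-1\ \le\ \rho(\gamma_+,D_-)\ \le\ \rho(\beta',D_+)=k,$$
$$k+1=\rho(\beta',D_-)\ \le\ \rho(\gamma_-,D_+)\ \le\ \rho(\beta',D_+)+1=k+1.$$

The permutation of $\gamma_\pm$ does not fix $n+1$. So, by Lemma 5(d), prescribing the last entry of the sign matrix loses none of the values of $\rho(\gamma_\pm,\cdot)$. Thus positive stabilization preserves the set of values of $\rho$, and negative stabilization shifts it up by $1$. The first preserves $e-n$, and the second lowers it by $2$. ∎

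**Definition.** For $L=\widehat\beta$, let $s_-(L)$ and $s_+(L)$ be the least and greatest elements of the set in Lemma 6.

**Proposition.** *The link invariants $s_\pm$ have the following properties.*

1. *A band move changes each of $s_-$ and $s_+$ by at most $1$.*
2. $s_-(O_a)=-a$, *and* $s_+(L\sqcup O_b)=s_+(L)+b$.
3. *If $J$ is a knot, then $s_+(J)\le s_-(J)+2$.*
4. *If $\beta\in B_n$, then $s_+(\widehat\beta)\ge e(\beta)-n+2$.*

*Proof.* (1) By Lemma 1, we may take the move to be $\beta\mapsto\sigma_i\beta$. This raises $e$ by $1$. By Lemma 5(a), it changes each of $\min_D\rho$ and $\max_D\rho$ by $0$ or $-1$.

(2) For the empty word in $B_a$ we have $\rho(1,D)=r(D)$, whose least value is $0$. By Lemma 5(b), adding a trivial string raises both $n$ and $\max_D\rho$ by $1$.

(3) If $J=\widehat\beta$, then $\pi$ is a single cycle. By Lemma 5(d), the only values of $\rho(\beta,\cdot)$ are $\rho(\beta,1)$ and $\rho(\beta,E_1)$. They differ by at most $1$, by (F3).

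(4) For a word $w$ of length $\ell$, choose $D$ with $\det D=(-1)^{\ell+1}$. Then $DM_w(t)$ has determinant $-1$ for every $t$, so it is never the identity. Hence $\rho(w,D)\ge1$. ∎

**Slice-Bennequin Inequality.** *Let $n\ge1$ and $\beta\in B_n$. Then*
$$\chi_s(\widehat\beta)\le n-e(\beta).$$

*Proof.* Let $F\subset D^4$ have boundary $\widehat\beta$ and no closed components.

If $\widehat\beta$ has more than one component, choose $i$ with $i$ and $i+1$ in different cycles of $\pi$. The closure of $\sigma_i\beta$ has one component fewer, and it bounds $F$ with a band added in a collar of $S^3$. This operation lowers both $\chi(F)$ and $n-e(\beta)$ by $1$. We may therefore assume that $K=\widehat\beta$ is a knot, in which case $F$ is connected.

Take $L_0,\dots,L_k$ as in Lemma 2, with $L_j$ a knot. The Proposition gives
$$\begin{aligned}
e(\beta)-n+2+b&\le s_+(K\sqcup O_b)&&\text{by (4) and (2)}\\
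&\le s_+(L_j)+(k-j)&&\text{by (1)}\\
&\le s_-(L_j)+2+(k-j)&&\text{by (3)}\\
&\le s_-(O_a)+2+k&&\text{by (1)}\\
&=-a+2+k&&\text{by (2)}.
\end{aligned}$$
Therefore $\chi(F)=a+b-k\le n-e(\beta)$. ∎

**Question.** For a knot $K$, how is $s_+(K)-1$ related to Rasmussen's $s(K)$ and to $2\tau(K)$?

## 4. Nonsliceness results and complex curves

A braid is *quasipositive* if it is a product of conjugates of the generators $\sigma_i$.

**Corollary.** *If $\beta=w_1\sigma_{i_1}w_1^{-1}\cdots w_k\sigma_{i_k}w_k^{-1}\in B_n$, then $\chi_s(\widehat\beta)=n-k$.*

*Proof.* Since $e(\beta)=k$, we have $\chi_s(\widehat\beta)\le n-k$. Deleting the $k$ displayed generators leaves the trivial braid. So $\widehat\beta$ is obtained from $O_n$ by $k$ band moves, and it bounds a surface in $D^4$ made of $n$ disks and $k$ bands. ∎

**Examples.** (1) The $(p,q)$ torus knot is the closure of $(\sigma_1\cdots\sigma_{p-1})^q$. It has $\chi_s=p-q(p-1)$, and therefore slice genus $(p-1)(q-1)/2$.

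(2) A knot is *strongly quasipositive* if it is the closure of a braid as in the Corollary, with each factor of the form $(\sigma_i\cdots\sigma_{j-1})\sigma_j(\sigma_i\cdots\sigma_{j-1})^{-1}$, $i\le j$. In that case the disks and bands form a Seifert surface in $S^3$ of Euler characteristic $n-k$. If the knot is slice, the Corollary shows that this surface is a disk. So no nontrivial strongly quasipositive knot is slice. This is the obstruction that Rudolph applies to pretzel knots and iterated doubles in [16, §4].

Now regard $D^4$ as the unit ball in $\mathbb C^2$.

**Proposition.** *Let $V\subset\mathbb C^2$ be an algebraic curve that is transverse to $S^3$ and has no singular point in $D^4$. Then*
$$\chi_s(V\cap S^3)=\chi(V\cap D^4).$$

*Proof* (following [16]). Write $V=f^{-1}(0)$, with $f$ square-free of degree $d$. A small change in the coefficients of $f$ changes $V\cap D^4$ only by an isotopy. We may therefore assume that the projective closure of $V$ is nonsingular and meets the line at infinity transversally.

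Let $B$ be a sufficiently large round ball about the origin. Then $V\cap\partial B$ is the closure of the full twist $(\sigma_1\cdots\sigma_{d-1})^d\in B_d$, whose exponent sum is $d(d-1)$. The genus formula for plane curves gives
$$\chi(V\cap B)=2-(d-1)(d-2)-d=d-d(d-1).$$

Put $W=V\cap(B\setminus\operatorname{Int}D^4)$. The squared distance from the origin is strictly subharmonic on $V$, so it has no local maximum there. Hence $V\cap D^4$ has no closed components, and every component of $W$ reaches $\partial B$.

Let $F\subset D^4$ be any surface with boundary $V\cap S^3$ and no closed components. After smoothing along $S^3$, the union $F\cup W$ is a surface in $B$ with boundary $V\cap\partial B$ and no closed components. The slice-Bennequin inequality gives
$$\chi(F)+\chi(W)\le d-d(d-1)=\chi(V\cap D^4)+\chi(W).$$
Thus $\chi(F)\le\chi(V\cap D^4)$, and $V\cap D^4$ itself attains the bound. ∎

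**Corollary** (Kronheimer–Mrowka [8]). *For the link of an isolated plane curve singularity, $\chi_s$ equals the Euler characteristic of the Milnor fiber.*

*Proof.* The Milnor fiber is the intersection of a small ball with a nonsingular curve $f=\delta$. This curve meets the boundary sphere transversally, in a link isotopic to the link of the singularity. Rescale the ball and apply the Proposition. ∎
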